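\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[totalwidth=16cm,totalheight=24cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}^2}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\RP}{\mathbb{RP}^1}
\newcommand{\PSL}{\mathrm{PSL}(2,\R)}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Sp}{\mathrm{Sp}(2n,\R)}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ddb}{\partial_z\partial_{\bar z}}

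\title{Harmonic Extensions of Positive Quasi-Circles in Flag Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a simple Lie group with a $\Theta$-positive structure, and let $X$ be its symmetric space. We show that every quasi-symmetric positive circle in the flag manifold of $G$ bounds a unique harmonic $\Theta$-quasi-isometric embedding of the hyperbolic plane into $X$. This extends to all positive structures the higher rank Schoen conjecture, proved by Riestenberg and Smillie for $\PGL(d,\R)$. For $G=\Sp$ we also identify the harmonic maps so obtained. Up to orientation, they are exactly the Lipschitz harmonic maps whose complex-linear derivative is uniformly invertible. The proof approximates the circle by limit curves of closed surface groups, with estimates that do not depend on the genus.
\end{abstract}

\maketitle

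\section{Introduction}

A homeomorphism of the circle is quasi-symmetric when it is the boundary value of a quasi-isometry of the hyperbolic plane $\HH$. Schoen conjectured that exactly one of these quasi-isometries is harmonic. The proof was completed by Markovic \cite{Mar}, and Benoist and Hulin \cite{BH} extended the result to all symmetric spaces of rank one. The harmonic maps in question had been described earlier by Wan \cite{Wan}: they are the harmonic diffeomorphisms with bounded Hopf differential. The universal Teichm\"uller space can therefore be seen either at infinity or through harmonic maps.

In higher rank, the cyclic order of the circle is replaced by the $\Theta$-positive structures of Guichard and Wienhard \cite{GW}. They exist for four families of simple groups: the split groups, the Hermitian groups of tube type, the groups $\mathrm{SO}(p,q)$, and the real forms with restricted root system $F_4$. Representations of a closed surface group with a positive limit curve fill connected components of the representation variety \cite{GLW,BGLPW}. Hitchin and maximal representations are the main examples. Without a group action, the following is known. The terminology is recalled in Section \ref{sec:prelim}.

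\begin{theorem}[Riestenberg--Smillie \cite{RS}]\label{thm:RS}
Every quasi-symmetric positive map from $\RP$ to the manifold of full flags of $\R^d$ is the boundary map of a unique harmonic map $\HH\to\PGL(d,\R)/\mathrm{PO}(d)$ that is quasi-isometric for all simple roots.
\end{theorem}

The introduction of \cite{RS} proposes the extension of this theorem to $\Theta$-positive maps. Our first theorem gives that extension. We write $\cF$ for the flag manifold of type $\Theta$, and we call a map $\RP\to\cF$ a \emph{positive circle} if it sends cyclically ordered tuples to positive tuples.

\begin{definition}\label{def:qs}
Let $\cK$ be a compact subset of the space of positive quadruples modulo $G$. A positive circle $\xi$ is \emph{$\cK$-quasi-symmetric} if the class of $\big(\xi g(\infty),\xi g(-1),\xi g(0),\xi g(1)\big)$ lies in $\cK$ for all $g\in\PGL(2,\R)$. It is \emph{quasi-symmetric} if this holds for some $\cK$.
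\end{definition}

\begin{theorem}\label{thm:A}
Let $G$ be a simple Lie group with a $\Theta$-positive structure, and let $X$ be its symmetric space. Every quasi-symmetric positive circle in $\cF$ is the boundary map of a unique harmonic $\Theta$-quasi-isometric embedding $\HH\to X$. Every $\Theta$-quasi-isometric embedding with positive boundary map is at bounded distance from a unique harmonic map, and its boundary map is quasi-symmetric.
\end{theorem}

Theorem \ref{thm:A} does not say how to recognize these harmonic maps without knowing their boundary values. We answer this for $G=\Sp$. Here $X$ is the Siegel space of symmetric matrices $Z$ with $Y=\operatorname{Im}Z>0$, and $\cF$ is the space of Lagrangians. A positive circle is either increasing or decreasing. Our convention is that the boundary of the \emph{diagonal disc} $z\mapsto z\,\Id$ is increasing. For a map $f=Z(z)$ from the upper half-plane to $X$, we denote by $\sigma_1\geq\dots\geq\sigma_n$ the singular values of
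$$(\operatorname{Im}z)\,Y^{-1/2}\,(\partial_zZ)\,Y^{-1/2}.$$
These functions do not depend on the coordinates, and they equal $1$ for the diagonal disc.

\begin{theorem}\label{thm:B}
Let $f$ be a harmonic map from $\HH$ to the Siegel space. The following are equivalent.
\begin{enumerate}[(1)]
\item $f$ is the harmonic extension of an increasing quasi-symmetric circle of Lagrangians.
\item $f$ is Lipschitz and $\inf\sigma_n>0$.
\item $f$ is Lipschitz and $\sigma_n\geq1$.
\end{enumerate}
In that case, the Lipschitz constant of $f$ and the quasi-symmetry of the circle bound each other, with bounds that depend only on $n$.
\end{theorem}

On a closed surface, a representation into $\Sp$ is maximal exactly when one block of its Higgs field is invertible, that is, when $\sigma_n>0$ \cite{GGM}. Theorem \ref{thm:B} is the universal form of this correspondence, and it applies to every hyperbolic surface.

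\begin{corollary}\label{cor}
Let $\Gamma$ be any Fuchsian group and $\rho:\Gamma\to\Sp$ a representation. The $\rho$-equivariant increasing quasi-symmetric circles are in bijection with the $\rho$-equivariant Lipschitz harmonic maps with $\inf\sigma_n>0$. For maximal representations of closed surface groups, the supremum of the energy density and the quasi-symmetry of the limit curve bound each other independently of the genus.
\end{corollary}

Apart from \cite{RS}, the closest results are the following. Labourie and Toulisse \cite{LT} treat maximal surfaces spanning quasi-circles for $\mathrm{SO}(2,n)$, which corresponds to conformal harmonic maps in rank two. Li and Mochizuki \cite{LM} solve the Hitchin equation on the disc for bounded differentials in the Hitchin section. Bronstein, Davalo and Li \cite{BDL} deduce Anosov properties from the Higgs field for certain cyclic Higgs bundles. Theorem \ref{thm:B} assumes neither conformality nor cyclic symmetry. We prove it only for the symplectic group, which leaves the following question.

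\begin{question}
For the other non-split positive structures, are the maps of Theorem \ref{thm:A} also characterized by a uniform pointwise condition on the Higgs field?
\end{question}

Our method is the one used for convex sets of anti-de Sitter space by Mesbah \cite{Mes}, following Bonsante, Danciger, Maloni and Schlenker \cite{BDMS}. The data are approximated, with uniform constants, by data invariant under closed surface groups. The problem is solved on the closed surfaces, and a properness estimate allows one to pass to the limit. The proof of Proposition \ref{prop:closed} follows \cite{BH,RS}. Once Lemma \ref{lem:drift} is known, the existence in Theorem \ref{thm:A} could also be sought through the stability criterion of \cite{RS}. The closed surfaces give more, since they carry the condition on $\sigma_n$ to the limit. The main new estimate is Proposition \ref{prop:proper}, a maximum principle for an averaged Gromov product.

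\subsection*{Outline of the paper}
Section \ref{sec:prelim} collects the results that we quote. Section \ref{sec:circles} studies quasi-symmetric positive circles and their coarse extensions. In Section \ref{sec:boundary} we control the harmonic map by its boundary map, and the boundary map by the harmonic map. In Section \ref{sec:approx} we approximate circles by equivariant ones, and harmonic maps by asymptotically diagonal ones. Section \ref{sec:proof} contains the proofs of the main theorems.

\section{Preliminaries}\label{sec:prelim}

We use the upper half-plane and the disc $\DD$ as models of $\HH$, with base point $o$ corresponding to $i$ and to $0$. We write $a_t$ for the map $z\mapsto e^tz$ of the half-plane, and $\omega_z$ for the harmonic measure of $\partial\HH=\RP$ seen from $z$. The letter $C$ denotes constants that may change from line to line.

\subsection{Positivity}
From now on $G$ is the automorphism group of the Lie algebra, and $G^0$ is its identity component. Fix transverse flags $F_0,F_\infty\in\cF$, with common stabilizer $L$. The unipotent radical $U$ of the stabilizer of $F_\infty$ acts simply transitively on the flags transverse to $F_\infty$. We order the restricted roots so that the roots of its Lie algebra $\fu$ are positive. The algebra $\fu$ is graded, and generated by its part $\fu_1=\bigoplus_{\alpha\in\Theta}\fu_\alpha$ of degree one. Let $\pi:U\to\fu_1$ be the natural homomorphism. Either $\Theta$ contains all simple roots, or the root system is $B$, $C$ or $F_4$ and $\Theta$ consists of the long simple roots.

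Facts (P1)--(P3) below are in \cite{GW,GLW}, and (P4) is in \cite{GW,GLW,BGLPW}.

\begin{enumerate}[(P1)]
\item Each $\fu_\alpha$ contains a sharp open convex cone $\cC_\alpha$. The group $L^0$ acts transitively on $\cC=\prod\cC_\alpha$, with compact stabilizers. The root space of $\alpha\in\Theta$ is a line spanned by a vector of $\overline{\cC_\alpha}$. For a suitable word $\alpha_1\cdots\alpha_N$ containing every letter of $\Theta$, the products $\exp x_1\cdots\exp x_N$ with $x_i\in\cC_{\alpha_i}$ form an open semigroup $U^+$, which is an ideal in its closure. In particular, $\pi$ is proper on $\overline{U^+}$ and vanishes there only at the identity. We order $\fu_1$ by $\overline\cC$.

\item The set $\cD=U^+F_0$ is a connected component of the set of flags transverse to $F_0$ and $F_\infty$. It is also the orbit of $F_\infty$ under the analogous semigroup fixing $F_0$. The involution $\Sigma_0\in G$ acting by $(-1)^k$ in degree $k$ exchanges $\cD$ and $\cD^\vee=(U^+)^{-1}F_0$. Each flag of $\cD$ is transverse to each flag of $\overline{\cD^\vee}$.

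\item A tuple is \emph{positive} if it is $G$-equivalent to $(F_\infty,F_0,u_1F_0,u_1u_2F_0,\dots)$ with $u_i\in U^+$. Positivity passes to subtuples and is invariant under dihedral permutations. It is open and closed among pairwise transverse tuples. The flags that can be inserted between two consecutive flags $A,B$ of a positive tuple form the \emph{diamond} $\cD(A,B)$, whose closure depends continuously on the tuple. If $(A_1,B_1,\dots,A_k,B_k)$ is positive, then any choice of one flag in each $\overline{\cD(A_i,B_i)}$ is a positive tuple.

\item Fix $v_0\in\cC$. We have $\exp(tv_0)\in U^+$ for $t>0$. There is a homomorphism $\iota:\PGL(2,\R)\to G$ sending $x\mapsto x+t$ to $\exp(tv_0)$ and $x\mapsto-x$ to $\Sigma_0$. Let $\Gamma$ be a torsion-free cocompact Fuchsian group, and let $\rho:\Gamma\to G^0$ be in the connected component of $\iota|_\Gamma$. Then there is a continuous $\rho$-equivariant positive circle. The images of nontrivial elements are proximal on $\cF$, and the circle sends attracting fixed points to attracting flags.
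\end{enumerate}

For transverse flags $(A,B)=\phi(F_0,F_\infty)$ we set $\Sigma(A,B)=\phi\Sigma_0\phi^{-1}$. It does not depend on $\phi$, and $\Sigma(A,B)=\Sigma(B,A)$.

For $\Sp$, the group $U$ is the space of symmetric matrices, $U^+$ is the positive definite cone, and we take $v_0=\Id$.

\subsection{Quasi-isometric embeddings}
A coarse Lipschitz map $f:\HH\to X$ is a \emph{$\Theta$-quasi-isometric embedding} if there is $M$ such that each $\alpha\in\Theta$ takes a value at least $d(z,w)/M-1$ on the Cartan projection of $(f(z),f(w))$, for all $z,w$. We use the Morse lemma and the local-to-global principle of Kapovich, Leeb and Porti \cite{KLP1,KLP2} in the following form.

\begin{enumerate}[(M1)]
\item Such a map has a continuous boundary map $\RP\to\cF$, unchanged by bounded modifications. The images of the two ends of a geodesic are transverse. Seen from $f(z)$, they are uniformly transverse in terms of the constants of $f$ and of the distance from $z$ to the geodesic. If embeddings with fixed constants converge locally uniformly, then their boundary maps converge.

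\item For any constants there are a radius $R$ and new constants with the following property. Suppose that on each ball of radius $R$, a map is within distance $1$ of some $\Theta$-quasi-isometric embedding with the given constants. Then it is a $\Theta$-quasi-isometric embedding with the new constants.
\end{enumerate}

\subsection{Harmonic maps and Higgs bundles}
A harmonic map $f:\HH\to X$ is real analytic, and it pulls convex functions back to subharmonic functions. It satisfies $\Delta d(f,x)^2\geq2|df|^2$ for $x\in X$, and $\Delta|df|^2\geq-2|df|^2$. By Green's formula and the mean value inequality,
\begin{equation}\label{eq:grad}
d(f,x)^2\leq d(f(z),x)^2+A\ \text{ on }B(z,R+2)\quad\Longrightarrow\quad|df|^2\leq C_RA\ \text{ on }B(z,R).
\end{equation}
Uniformly Lipschitz harmonic maps with $f(o)$ bounded have a subsequence that converges smoothly on compact sets.

A harmonic map from $\DD$ to the Siegel space is equivalent, up to $\Sp$, to a holomorphic bundle $V$ of rank $n$, symmetric holomorphic maps $\beta:V\to V^*$ and $\gamma:V^*\to V$, and a Hermitian metric $h$ on $V$ solving
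\begin{equation}\label{eq:hitchin}
\mathcal E(h):=\Omega(h)+\beta^*\beta-\gamma\gamma^*=0,\qquad\Omega(h)=\partial_{\bar z}(h^{-1}\partial_zh).
\end{equation}
This is the Hitchin equation for the Higgs field $\left(\begin{smallmatrix}0&\gamma\\\beta&0\end{smallmatrix}\right)dz$ on $V\oplus V^*$. Put $p=1-|z|^2$. The $\sigma_i$ are the singular values of $p\beta$, and $|df|^2$ is a constant multiple of $p^2(|\beta|^2+|\gamma|^2)$.

For two metrics, set $\delta(h,h')=\log\big(\frac1{2n}\operatorname{tr}(h^{-1}h'+h'^{-1}h)\big)\geq0$. If $h'$ is a solution, then by \cite[Lemma 3.1]{Sim},
\begin{equation}\label{eq:simpson}
\ddb\,\delta(h,h')\geq-C\,|\mathcal E(h)|_h.
\end{equation}
On a closed disc inside $\DD$, the Dirichlet problem for the Hitchin equation on $V\oplus V^*$ has a unique solution \cite{Don}. If the boundary metric comes from $V$, then so does the solution, by uniqueness. Locally bounded families of solutions are locally bounded in $C^\infty$ (see \cite[Section 2]{LM}).

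\section{Quasi-symmetric positive circles}\label{sec:circles}

\subsection{Transversality}
For $\PGL(d,\R)$, a quantitative form of the next lemma is proved in \cite{SSS}.

\begin{lemma}\label{lem:transverse}
Let $E\in\cF$. Every flag of $\cD$ that is close enough to $F_0$ is transverse to $E$. Hence a continuous positive circle is transverse to $E$ outside a finite set.
\end{lemma}

\begin{proof}
We first show that $\overline\cD$ contains the orbit of $F_0$ under the Weyl group $W$. Suppose that it contains $wF_0$, and let $s_\alpha$ be a simple reflection. If $\alpha\notin\Theta$, then $s_\alpha$ is represented in $L^0$, which preserves $\cD$. If $\alpha\in\Theta$ and $s_\alpha wF_0\neq wF_0$, then one of the root groups of $\pm\alpha$ moves $wF_0$, and its orbit tends to $s_\alpha wF_0$ at both ends. By (P1) and (P2), one half of this root group preserves $\overline\cD$. In both cases $s_\alpha wF_0\in\overline\cD$. Since $\Sigma_0$ fixes each $wF_0$, these flags also lie in $\overline{\cD^\vee}$.

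By the Bruhat decomposition, $E=\phi_1wF_0$, where $(\phi_t)_{t\in[0,1]}$ is a path in the stabilizer of $F_0$ starting at the identity. If $F\in\cD$ is close enough to $F_0$, then all the flags $\phi_t^{-1}F$ are transverse to $F_\infty$. They are also transverse to $F_0$, so they stay in the component $\cD$. By (P2), $\phi_1^{-1}F$ is transverse to $wF_0$, which is the first assertion.

On each side of any of its points, a positive circle lies in a diamond having that point as an extremity. The closed set where the circle is not transverse to $E$ is therefore discrete.
\end{proof}

\subsection{Compactness}
The stabilizer of $v_0$ in $L$ is compact. It thus fixes a point $x_0$ of the parallel set of $(F_0,F_\infty)$ in $X$. Every positive triple has the form $\phi(F_\infty,F_0,uF_0)$ with $u\in U^+$ and $\pi(u)=v_0$. We call $\phi x_0$ its \emph{center}. The center is a continuous $G$-equivariant function of the triple. A positive circle $\xi$ is \emph{normalized} if $\xi(\infty,0,1)$ has this form with $\phi=1$.

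\begin{lemma}\label{lem:compact}
The normalized $\cK$-quasi-symmetric positive circles are continuous, and they form a compact set for uniform convergence.
\end{lemma}

\begin{proof}
Write $\xi(x)=u(x)F_0$ and $m=\pi\circ u$. Since $\cK$ is compact, there is $K$ such that
\begin{equation}\label{eq:doubling}
K^{-1}\big(m(x)-m(x-t)\big)\leq m(x+t)-m(x)\leq K\big(m(x)-m(x-t)\big)
\end{equation}
for all $x\in\R$ and $t>0$. Moreover $m(0)=0$ and $m(1)=v_0$. As for real quasi-symmetric functions, it follows that $m$ is uniformly H\"older on bounded intervals, and that $m(y)-m(x)$ stays in a compact subset of $\cC$ for fixed $x<y$. By (P1), the circles are equicontinuous on bounded intervals.

The quadruples $\xi(\infty,-1,0,1)$ lie in a compact set of positive quadruples. So $x\mapsto\xi(-1/x)$ is normalized by a bounded element of $G$, and this gives equicontinuity at $\infty$.

For fixed $x<y$, the triple $\xi(\infty,x,y)$ has bounded center, and its class stays in a compact set determined by $\cK$. It therefore remains positive in the limit. Hence every limit is a positive circle, and it is $\cK$-quasi-symmetric.
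\end{proof}

\subsection{The coarse extension}
For $g\in\PSL$, let $c_\xi(g)$ be the center of $\xi g(\infty,0,1)$. If $\xi$ is $\cK$-quasi-symmetric, Lemma \ref{lem:compact} bounds $d(c_\xi(g),c_\xi(gg'))$ for $g'$ in any compact set. So $c_\xi$ is coarse Lipschitz, and up to a bounded error it depends only on $go\in\HH$. We say that $f:\HH\to X$ is \emph{within distance $D$ of $c_\xi$} if $d(f(go),c_\xi(g))\leq D$ for all $g$.

\begin{lemma}\label{lem:coarse}
If $\xi$ is $\cK$-quasi-symmetric, then $c_\xi$ is a $\Theta$-quasi-isometric embedding with boundary map $\xi$, and its constants depend only on $\cK$. Conversely, if a $\Theta$-quasi-isometric embedding $f$ has a positive boundary map $\xi$, then $\xi$ is quasi-symmetric and $f$ is at bounded distance from $c_\xi$.
\end{lemma}

\begin{proof}
Let $\xi$ be normalized and $t\geq0$. Then $c_\xi(a_t)=\ell x_0$, where $\ell\in L^0$ and $\ell v_0=m(e^t)$. By \eqref{eq:doubling}, $m(e^t)\geq C^{-1}e^{\lambda t}v_0$ for some $\lambda=\lambda(K)>0$. Since $\ell^{-1}$ preserves $\cC$, its norm on $\fu_1$ is at most $Ce^{-\lambda t}$. Write $\ell x_0=\exp(Y)x_0$, where $Y$ lies in the Lie algebra of $L$ and is symmetric with respect to $x_0$. As $\fu_1$ generates $\fu$,
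\begin{equation}\label{eq:eigen}
\text{all eigenvalues of }\operatorname{ad}Y\text{ on }\fu\text{ are at least }\lambda t-C.
\end{equation}
So for large $t$, each $\alpha\in\Theta$ is at least $\lambda t-C$ on the Cartan projection of $\ell$, and the attracting flag of $\exp Y$ is $F_\infty=\xi(\infty)$. Applying this to every $\xi\circ g$ proves the first assertion.

For the converse, move $f(go)$ to $x_0$. By (M1), the quadruple $\xi g(\infty,-1,0,1)$ then lies in a fixed compact set of pairwise transverse quadruples. By (P3), the positive ones form a compact subset of it.
\end{proof}

For $\zeta\in\partial_\infty X$, let $b_\zeta$ be a Busemann function, decreasing towards $\zeta$. Let $dk$ be the Haar probability measure on the stabilizer of $o$ in $\PSL$.

\begin{lemma}\label{lem:drift}
For every $\cK$ and $T$ there is $R$ such that, for all $\cK$-quasi-symmetric positive circles $\xi$, all $g$ and all $\zeta$,
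$$\int b_\zeta\big(c_\xi(gka_R)\big)\,dk\geq b_\zeta\big(c_\xi(g)\big)+T.$$
In particular, $b_\zeta\circ c_\xi$ is never at bounded distance from a harmonic function.
\end{lemma}

\begin{proof}
We may assume that $g=1$, that $\xi$ is normalized, and that $b_\zeta(x_0)=0$. Choose a Weyl chamber at infinity containing $\zeta$, and let $E\in\cF$ be its flag of type $\Theta$. We first estimate $b_\zeta(c_\xi(a_R))=b_\zeta(\exp(Y)x_0)$, where $Y$ is as in \eqref{eq:eigen} with $t=R$.

Suppose that $E=F_0$. Let $Z$ be the unit vector at $x_0$ pointing to $\zeta$. By convexity, $b_\zeta(\exp(Y)x_0)\geq\langle Y,-Z\rangle$. After conjugating $Y$ and $Z$ by the stabilizer of $x_0$ in $L^0$, we may assume that $-Z$ is dominant.

A dominant vector is a nonnegative combination of the vectors $\mu^\sharp$ dual to the roots $\mu$ of $\fu$. This is clear if $\Theta$ contains all simple roots. Otherwise $L$ has only short roots, so $\fu$ contains all positive long roots. The long roots form a root system of full rank, for which our vector is still dominant, and the claim follows.

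If $X_\mu$ is a unit vector in the root space of $\mu$, then $\langle Y,\mu^\sharp\rangle=\langle[Y,X_\mu],X_\mu\rangle\geq\lambda R-C$. Since $|Z|=1$, we obtain
\begin{equation}\label{eq:buse}
b_\zeta(c_\xi(a_R))\geq\lambda'R-C,\qquad\lambda'=\lambda'(\cK)>0.
\end{equation}

Suppose next that $E=uF_0$, with $u$ in a compact subset of $U$. By \eqref{eq:eigen}, $u$ moves both $x_0$ and $\exp(Y)x_0$ by a bounded amount. So \eqref{eq:buse} still holds, with $C$ depending on the compact set.

The circles $\xi\circ k$ are normalized by bounded elements of $G$. Hence \eqref{eq:buse} holds for $c_\xi(ka_R)$, with a constant $C(\varepsilon)$, whenever $(\xi k(\infty),E)$ is at distance at least $\varepsilon$ from the non-transverse pairs. By Lemmas \ref{lem:transverse} and \ref{lem:compact} and Dini's theorem, the measure of the remaining $k$ tends to $0$ with $\varepsilon$, uniformly in $\xi$ and $E$. For these $k$ the integrand is at least $-C(R+1)$, with $C$ independent of $\varepsilon$. Choosing first $\varepsilon$ small and then $R$ large gives the inequality. The last assertion follows from the mean value property.
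\end{proof}

\section{Boundary maps}\label{sec:boundary}

\subsection{Control of the harmonic map}

\begin{proposition}\label{prop:closed}
Let $\xi$ be a $\cK$-quasi-symmetric positive circle, equivariant under a representation $\rho:\Gamma\to G^0$ of a torsion-free cocompact Fuchsian group. Then there is a $\rho$-equivariant harmonic map $f$. Its Lipschitz constant and its distance to $c_\xi$ are bounded in terms of $\cK$ alone.
\end{proposition}

\begin{proof}
Suppose that $\rho(\Gamma)$ fixes a point $\zeta\in\partial_\infty X$. Then $b_\zeta\circ c_\xi$ has additive periods under $\Gamma$. By Hodge theory, it is at bounded distance from a harmonic function with the same periods, contrary to Lemma \ref{lem:drift}. So $f$ exists by Corlette's theorem \cite{Cor}.

Let $D$ be the maximum of $d(f(go),c_\xi(g))$. We may assume that it is positive and attained at $g=1$. Take $R$ from Lemma \ref{lem:drift} with $T=1$, and put
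$$x=f(o),\qquad y=c_\xi(1),\qquad x_k=f(ka_Ro),\qquad y_k=c_\xi(ka_R).$$
We have $d(f,y)\leq D+C$ on $B(o,R+2)$, so \eqref{eq:grad} gives $d(x,x_k)\leq C\sqrt{D+1}$. The quadrilateral inequality of $\mathrm{CAT}(0)$ spaces yields
$$d(x_k,y)^2+d(x,y_k)^2\leq d(x,y)^2+d(x_k,y_k)^2+2\,d(x,x_k)\,d(y,y_k)\leq2D^2+C\sqrt{D+1}.$$
The mean of $d(x_k,y)^2$ is at least $D^2$, by subharmonicity. Let $\zeta$ be the end of the ray from $y$ through $x$. Then $d(x,y_k)\geq D+b_\zeta(y_k)-b_\zeta(y)$, so the mean of $d(x,y_k)^2$ is at least $(D+1)^2$. Thus $2D+1\leq C\sqrt{D+1}$, which bounds $D$. The Lipschitz bound follows from \eqref{eq:grad}.
\end{proof}

\begin{lemma}\label{lem:unique}
If $\xi$ is a quasi-symmetric positive circle, then at most one harmonic map is at bounded distance from $c_\xi$.
\end{lemma}

\begin{proof}
Let $f,f'$ be two such maps. They are Lipschitz by \eqref{eq:grad}, and $d(f,f')$ is bounded and subharmonic. We recenter along a maximizing sequence and pass to a limit, using Lemma \ref{lem:compact}. We may thus assume that $d(f,f')$ attains its supremum, and so is constant.

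Suppose that the constant is positive. By the second variation formula \cite{SY}, the unit vector $Z$ pointing from $f$ to $f'$ is parallel along $f$, and the curvature term in $Z$ and $df$ vanishes. In a symmetric space this means that $[Z,df]=0$. Then $Z$ points to a fixed $\zeta\in\partial_\infty X$, and the Hessian of $b_\zeta$ vanishes on the image of $df$. So $b_\zeta\circ f$ is harmonic, contrary to Lemma \ref{lem:drift}.
\end{proof}

\subsection{Properness of the boundary map}
In the rest of this section, $X$ is the Siegel space. A point $x\in X$ is a Euclidean norm $|\cdot|_x$ on $\R^{2n}$ compatible with the symplectic form. For a subspace $W$ with a chosen basis, $|W|_x$ denotes the volume of that basis. If $W\neq0$ is isotropic, then $\log|W|_x$ is a positive multiple of a Busemann function.

Let $\cH(\Lambda)$ be the set of $\Lambda$-Lipschitz harmonic maps with $\sigma_n\geq1/\Lambda$. It is invariant under $\PSL$ and compact modulo $\Sp$. We call a map \emph{monotone} if it is a $\Theta$-quasi-isometric embedding with increasing boundary map.

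The next lemma is a Schwarz lemma in the spirit of \cite{Li}.

\begin{lemma}\label{lem:schwarz}
Let $f$ be harmonic and equivariant under a cocompact Fuchsian group. If $\sigma_n>0$ everywhere, then $\sigma_n\geq1$.
\end{lemma}

\begin{proof}
Let $z_0$ be a minimum point of $\sigma_n$. Since $\beta^{-1}$ is symmetric, its norm is the maximum of $|\beta^{-1}(y,y)|/|y|^2$ over $y\in V^*$. Extend a maximizing vector at $z_0$ to a holomorphic section $y$ with $\nabla y(z_0)=0$. The function
$$\log|\beta^{-1}(y,y)|-\log|y|^2-\log p$$
is at most $-\log\sigma_n$, with equality at $z_0$. So it has a local maximum at $z_0$. Its first term is harmonic, and $\ddb\log p=-p^{-2}$. By \eqref{eq:hitchin}, we get at $z_0$
$$p^{-2}\leq\ddb\log|y|^2=\frac{|\beta^*y|^2-|\gamma y|^2}{|y|^2}\leq\sigma_n^2\,p^{-2}.\qedhere$$
\end{proof}

\begin{lemma}\label{lem:halfplane}
Let $f\in\cH(\Lambda)$, and let $W\neq0$ be isotropic. Then the function $b=\log|W|_f$ is not bounded above on any half-plane.
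\end{lemma}

\begin{proof}
We first show that $b$ is not harmonic on any ball. Otherwise it is harmonic everywhere, by analyticity. The gradient of $\log|W|$ is then parallel along $f$ and commutes with $df$. So $W$ and its image under the complex structure $f(z)$ are parallel for the metric connection, and both are preserved by the Higgs field. They define a parallel summand $V_1\cong W\otimes\mathbb C$ of $V$, with $\beta(V_1)=V_1^*$. The line bundle $\det V_1$ has a parallel unit section, because $W$ is real. In this frame, $\det(\beta|_{V_1})$ is a nowhere vanishing holomorphic function of modulus comparable to $p^{-\dim W}$. Its reciprocal tends to $0$ on $\partial\DD$, which is impossible.

By compactness of $\cH(\Lambda)$ and of the Grassmannians, there is therefore $\kappa>0$ such that the mean of $b$ over any circle of radius $1$ exceeds its value at the center by at least $\kappa$.

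Suppose that $b$ is bounded above on a half-plane $Q$. Let $\chi(w)$ be the harmonic measure, seen from $w$, of the arc that does not bound $Q$. Within distance $1$ of $\partial Q$ we have $\chi\geq1/C$, and so $b-T\chi\leq C-T/C$ there. On the other hand, $\chi$ decays exponentially along a ray orthogonal to $\partial Q$, and $b$ is Lipschitz. So $b-T\chi\geq-C\log T-C$ at the point of this ray at distance $\log T$. For large $T$, the supremum of $b-T\chi$ on $Q$ is thus approached at points whose unit circle lies in $Q$. This contradicts the mean value inequality with gain $\kappa$.
\end{proof}

\begin{proposition}\label{prop:proper}
For every $\Lambda$ there are $\cK$ and $D$ with the following property. If $f\in\cH(\Lambda)$ is monotone, then its boundary map $\xi$ is $\cK$-quasi-symmetric, and $f$ is within distance $D$ of $c_\xi$. In particular, a limit of monotone maps in $\cH(\Lambda)$ is monotone.
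\end{proposition}

\begin{proof}
For Lagrangians $F,F'$ with chosen bases, let $\langle F,F'\rangle$ be the absolute value of the determinant of their symplectic pairing. The Gromov product
$$(F|F')_x=\log\frac{|F|_x\,|F'|_x}{\langle F,F'\rangle}$$
is nonnegative, independent of the bases, and uniformly Lipschitz in $x$. For a monotone $f\in\cH(\Lambda)$, put
$$\Phi(z)=\iint\big(\xi(\theta)\,|\,\xi(\theta')\big)_{f(z)}\,d\omega_z(\theta)\,d\omega_z(\theta').$$
By (M1), the integrand is at most $C_f(1+d)$, where $d$ is the distance from $z$ to the geodesic $\theta\theta'$. So $\Phi$ is bounded, by a constant that a priori depends on $f$.

\medskip
\noindent\textbf{Claim.} \emph{Let $f_j\in\cH(\Lambda)$ be monotone, with $f_j(o)=x_0$ and $\sup\Phi_j\leq\Phi_j(o)+C_0$. Then along a subsequence, $\Phi_j(o)$ is bounded and $\xi_j$ converges pointwise to a positive circle.}
\medskip

The Claim implies the proposition. Applied at points where $\Phi\geq\sup\Phi-1$, it bounds $\sup\Phi$ in terms of $\Lambda$. Since $\Phi\geq0$, it then applies at every point. So the quadruples $\xi g(\infty,-1,0,1)$, seen from $f(go)$, lie in a compact set of positive quadruples that depends only on $\Lambda$. The statement on limits follows from Lemmas \ref{lem:compact} and \ref{lem:coarse}.

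We prove the Claim in three steps, with constants independent of $j$. We parametrize $\partial\DD$ by the angle.

\smallskip
\emph{Step 1: the cross-ratios are bounded.}
For disjoint arcs $I=[\theta_1,\theta_2]$ and $J=[\theta_3,\theta_4]$, write $F_i=\xi_j(\theta_i)$ and
$$B_j(I,J)=\log\frac{\langle F_1,F_3\rangle\langle F_2,F_4\rangle}{\langle F_2,F_3\rangle\langle F_1,F_4\rangle}.$$
In the chart where $F_4$ is at infinity, the other flags are matrices $A_1<A_2<A_3$, and $B_j(I,J)$ equals $\log\det(A_3-A_1)-\log\det(A_3-A_2)$. So $B_j$ is nonnegative. It is also additive in each arc.

Let $\Psi_j(t)$ be the mean over $\theta$ of $(\xi_j(\theta)|\xi_j(\theta+t))_{x_0}$. The mean over $\theta$ of $B_j([\theta,\theta+s],[\theta+t,\theta+t+s])$ is
\begin{equation}\label{eq:second}
\Psi_j(t+s)+\Psi_j(t-s)-2\Psi_j(t).
\end{equation}
Hence $\Psi_j$ is convex on $(0,2\pi)$. It is symmetric about $\pi$, so $-\Psi_j'$ is nonnegative and nonincreasing on $(0,\pi)$.

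Now average $\Phi_j(w)\leq\Phi_j(o)+C_0$ over the circle $|w|=1/2$. Replacing $f_j(w)$ by $x_0$ in the integrand costs a constant. The mean of $d\omega_w\otimes d\omega_w$ has density $P(\theta-\theta')$, where $P$ is the Poisson kernel of the point $1/4$. Therefore
$$\int_0^\pi\Psi_j\,(P-1)\,dt\leq C.$$
The function $P-1$ is strictly decreasing on $[0,\pi]$ with mean zero, so its primitive vanishing at $0$ is at least $t(\pi-t)/C$. Since $\Psi_j(t)=O(|\log t|)$ for each $j$, we may integrate by parts, and we get $\int_0^\pi t(\pi-t)(-\Psi_j')\leq C$. As $-\Psi_j'$ is nonincreasing, it follows that
\begin{equation}\label{eq:Psi}
\int_0^\pi\big(\Psi_j-\Psi_j(\pi)\big)\,dt=\int_0^\pi t\,(-\Psi_j')\,dt\leq C.
\end{equation}
In particular, \eqref{eq:second} is bounded for fixed $s,t$. Two disjoint arcs of length at most $s/2$, with $s$ small, are contained in $[\theta,\theta+s]$ and $[\theta+t,\theta+t+s]$ for a fixed $t$ and all $\theta$ in an interval of length $s/2$. By additivity, $B_j(I,J)$ is bounded for any fixed disjoint closed arcs $I,J$.

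\smallskip
\emph{Step 2: the circles converge modulo $\Sp$.}
Write $\xi_j=\phi_j\eta_j$ with $\phi_j\in\Sp$ and $\eta_j$ normalized. On $\R$, the circle $\eta_j$ is an increasing matrix function $A_j$. For fixed $x<y<z$, Step 1 bounds the ratios of $\det(A_j(z)-A_j(x))$ to $\det(A_j(z)-A_j(y))$ and to $\det(A_j(y)-A_j(x))$. So these three increments are comparable as quadratic forms. Hence each increment of $A_j$ is comparable to $A_j(1)-A_j(0)=\Id$. By Helly's theorem, a subsequence of $\eta_j$ converges pointwise to a positive circle $\eta$, which is continuous outside a countable set.

By (P3), $(\eta_j(\theta)|\eta_j(\theta+\pi))_{x_0}$ is uniformly bounded. The analogue of $\Psi_j$ for $\eta_j$ differs from $\Psi_j$ by a constant. So \eqref{eq:Psi} shows that the mean of $(\eta_j(\theta)|\eta_j(\theta'))_{x_0}$ over all pairs is bounded.

Take a Cartan decomposition of $\phi_j$, absorb the compact factors in $(f_j,\xi_j)$ and in $\eta_j$, and pass to a subsequence. We may then assume that $f_j\to f\in\cH(\Lambda)$ and
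$$\phi_j=\operatorname{diag}(d_j,d_j^{-1}),$$
where $d_j$ is diagonal with nonincreasing entries at least $1$. Absorbing also the bounded entries in $\eta_j$, we may assume that the first $l$ entries tend to infinity and that the others equal $1$. Put $N_j=\log\det d_j$ and
$$\psi_j(\theta)=\log\frac{|\phi_j\eta_j(\theta)|_{x_0}}{|\eta_j(\theta)|_{x_0}}-N_j\leq0,\qquad m_j=-\int\psi_j\,d\omega_o\geq0.$$
Then
\begin{equation}\label{eq:split}
(\xi_j(\theta)|\xi_j(\theta'))_{x_0}=2N_j+\psi_j(\theta)+\psi_j(\theta')+(\eta_j(\theta)|\eta_j(\theta'))_{x_0}.
\end{equation}
With the hypothesis of the Claim, this gives
\begin{equation}\label{eq:upper}
\sup\Phi_j\leq2N_j-2m_j+C.
\end{equation}
If $l=0$, the Claim is proved.

\smallskip
\emph{Step 3: $l\geq1$ is impossible.}
Let $E$ be the Lagrangian spanned by the last $n$ basis vectors. By Lemma \ref{lem:transverse}, there is a point of continuity of $\eta$ at which $\eta$ is transverse to $E$. Choose a closed arc $I$ around it, so small that the closed diamond of $\eta$ over $I$ consists of flags transverse to $E$. For large $j$ and $\theta\in I$, the flag $\eta_j(\theta)$ is then the graph $\gr S_j(\theta)$ of a uniformly bounded symmetric matrix, and $S_j\to S$ pointwise. We use the natural bases of graphs.

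The increments of $S_j$ and of $S$ on $I$ are definite. Indeed, the ordered pairs of flags in a diamond form a connected set of transverse pairs, so the signature of their difference is constant. It is definite for nearby points of a smooth increasing circle.

We have $\xi_j(\theta)=\gr(d_j^{-1}S_j(\theta)d_j^{-1})$ on $I$, and so $\psi_j\geq-C$ on $I$. Let $Q$ be a half-plane whose boundary arc lies in the interior of $I$. For $w\in Q$ we have $\omega_w(I)\geq1/2$, and the density of $\omega_w$ outside $I$ is at most $\varepsilon(w)=Ce^{-d(o,w)}$. Therefore
\begin{equation}\label{eq:psi}
\int\psi_j\,d\omega_w\geq-C-\varepsilon(w)\,m_j.
\end{equation}
Set $u_j(\theta,\theta')=(\xi_j(\theta)|\xi_j(\theta'))_{f_j(w)}-2N_j$. By \eqref{eq:split},
\begin{equation}\label{eq:lower}
u_j(\theta,\theta')\geq\psi_j(\theta)+\psi_j(\theta')-C\,d(o,w).
\end{equation}
Integrate \eqref{eq:lower} for one point $w\in Q$ with $\varepsilon(w)\leq1/2$, and compare with \eqref{eq:upper}. This shows that $m_j$ is bounded. As $\varepsilon(w)d(o,w)$ is bounded, \eqref{eq:psi} and \eqref{eq:lower} then show that the integral of $u_j$ over the complement of $I\times I$ is at least $-C$, uniformly in $w\in Q$. By \eqref{eq:upper},
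\begin{equation}\label{eq:II}
\iint_{I\times I}u_j\,d\omega_w\,d\omega_w\leq C\qquad\text{for all }w\in Q.
\end{equation}

Let $W$ be the span of the first $l$ basis vectors, and let $S^\flat$ be the lower right block of $S$ of size $n-l$. For $\theta\neq\theta'$ in $I$, the number $u_j(\theta,\theta')$ converges to
$$\log\big|\gr(0\oplus S^\flat(\theta))\big|_{f(w)}+\log\big|\gr(0\oplus S^\flat(\theta'))\big|_{f(w)}-\log\big|\det(S(\theta')-S(\theta))\big|.$$
Both graphs contain $W$. The norm induced on the symplectic reduction by $W$ is compatible with its symplectic form, and Gromov products in the reduction are nonnegative. So the sum of the first two terms is at least
$$2\log|W|_{f(w)}+\log\big|\det(S^\flat(\theta')-S^\flat(\theta))\big|.$$
Since $S(\theta')-S(\theta)$ is definite and bounded, Fischer's inequality bounds its determinant by $C$ times that of its block. Hence $\lim u_j\geq2\log|W|_{f(w)}-C$ on $I\times I$. Fatou's lemma applies, by \eqref{eq:lower}, and \eqref{eq:II} gives $\log|W|_{f(w)}\leq C$ on $Q$. This contradicts Lemma \ref{lem:halfplane}.
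\end{proof}

\subsection{Continuity}
Let $(f_t)$ be a family in $\cH(\Lambda)$, indexed by a compact interval. We call it a \emph{uniform path} if the following holds. Whenever $t_j-s_j\to0$ and $g_j\in\PSL$, the maps $f_{t_j}\circ g_j$ and $f_{s_j}\circ g_j$ have a common limit modulo $\Sp$, along a subsequence.

\begin{lemma}\label{lem:path}
If one map of a uniform path is monotone, then all of them are.
\end{lemma}

\begin{proof}
Otherwise there are $t_j,s_j$ with $t_j-s_j\to0$, such that $f_{s_j}$ is monotone and $f_{t_j}$ is not. By Proposition \ref{prop:proper} and Lemma \ref{lem:coarse}, the $f_{s_j}$ are $\Theta$-quasi-isometric embeddings with fixed constants. By (M2), so are the $f_{t_j}$ for large $j$.

Modulo $\Sp$, a subsequence of $f_{t_j}$ converges to a limit of the $f_{s_j}$, which is monotone. By (M1), the boundary map of $f_{t_j}$ sends $(0,1,\infty)$ to an increasing triple for large $j$. This boundary map is continuous and sends distinct points to transverse flags. So it is increasing on every cyclically ordered triple, and $f_{t_j}$ is monotone, a contradiction.
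\end{proof}

\section{Approximation}\label{sec:approx}

\subsection{Approximation of circles}
We return to an arbitrary positive structure. The next proposition extends \cite[Proposition 9.1]{BDMS}, which is the case of $\PSL$. The use of reflections is inspired by that paper and by the doubling of Hitchin representations in \cite{LMc}.

\begin{proposition}\label{prop:approx}
Let $\xi$ be a $\cK$-quasi-symmetric positive circle. There is $\cK'$, depending only on $\cK$, such that $\xi$ is a uniform limit of $\cK'$-quasi-symmetric positive circles, each equivariant under a representation into $G^0$ of a torsion-free cocompact Fuchsian group.
\end{proposition}

\begin{lemma}\label{lem:prox}
If $(A,B,A',B')$ is positive, then $T=\Sigma(A,B)\Sigma(A',B')$ and its inverse are proximal on $\cF$. The attracting flag of $T$ lies in $\cD(A,B)$.
\end{lemma}

\begin{proof}
Each of the two involutions exchanges two opposite diamonds. So $(B',A,TB',TA',B,A')$ is positive, and $T$ maps the diamond from $B'$ to $A'$ that contains $A$ onto $\cD(TB',TA')$. By induction, every finite part of
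$$(\dots,T^{-1}B',B',TB',\dots\ ;\ \dots,TA',A',T^{-1}A',\dots)$$
is positive. In the chart where $A'$ is at infinity, the sequence $T^mB'$ is increasing, and it lies between $T^{-1}A'$ and $TA'$. By (P1), it has limits $E^\pm$ as $m\to\pm\infty$. They are fixed by $T$, the tuple $(E^-,B',TB',E^+)$ is positive, and $E^+\in\cD(A,B)$.

Move $(E^-,E^+)$ to $(F_0,F_\infty)$, with $B'=uF_0$ and $u\in U^+$. Then $T\in L$ preserves $\cD$, and hence $\cC$. Moreover $T\pi(u)\geq\lambda\pi(u)$ for some $\lambda>1$. So $T^{-1}$ has spectral radius less than $1$ on $\fu_1$, and thus on $\fu$. This means that $E^+$ is attracting and $E^-$ is repelling.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:approx}]
\emph{The construction.}
Let $a_1,b_1,\dots,a_N,b_N$ be cyclically ordered points of $\RP$, with $N\geq3$. The geodesics $a_ib_i$ and the common perpendiculars of consecutive ones bound a compact right-angled polygon. Its reflection group $\Gamma$ is generated by the reflections $r_i$ in the geodesics $a_ib_i$, and the reflections $r_i'$ in the perpendiculars. The only relations say that the generators are involutions and that $r_i'$ commutes with $r_i$ and $r_{i+1}$.

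Given a positive tuple $(A_1,B_1,\dots,A_N,B_N)$, set $\rho(r_i)=\Sigma(A_i,B_i)$. By Lemma \ref{lem:prox}, $\rho(r_ir_{i+1})$ has attracting and repelling flags $E_i^\pm$. Set $\rho(r_i')=\Sigma(E_i^+,E_i^-)$. Both $\rho(r_i)$ and $\rho(r_{i+1})$ conjugate $\rho(r_ir_{i+1})$ to its inverse. They therefore exchange $E_i^+$ and $E_i^-$, and commute with $\rho(r_i')$. So $\rho$ is a representation of $\Gamma$, and it depends continuously on the tuple.

Since $U^+$ is connected, the tuple can be deformed, modulo $G$, to the image of $(a_1,b_1,\dots)$ under $x\mapsto\exp(xv_0)F_0$. For that tuple, $\rho=\iota|_\Gamma$. We apply (P4) to a torsion-free normal subgroup of finite index in $\Gamma\cap\PSL$. This gives a continuous positive circle that sends attracting fixed points to attracting flags. By density of these points, it is equivariant under all of $\Gamma$.

Apply the construction to the regular right-angled $2j$-gon $P_j$ centered at $o$, with $A_i=\xi(a_i)$ and $B_i=\xi(b_i)$. Call the result $(\Gamma_j,\rho_j,\xi_j)$.

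\smallskip
\emph{Uniform quasi-symmetry.}
Suppose that no $\cK'$ works for all $j$ and all $\cK$-quasi-symmetric $\xi$. Each $\xi_j$ depends continuously on $\xi$, and is equivariant under a cocompact group. By Lemma \ref{lem:compact}, the failure thus occurs along a sequence $j\to\infty$. We get circles $\xi^j$ and elements $g_j\in\PGL(2,\R)$ such that the classes of $\xi_jg_j(\infty,-1,0,1)$ leave every compact set, where $\xi_j$ is now built from $\xi^j$.

By equivariance, we may assume that $g_jo\in P_j$. We replace $P_j$ by $g_j^{-1}P_j$, compose both circles with $g_j$, and normalize $\xi^j$. By Lemma \ref{lem:compact}, we may then assume that $\xi^j$ converges uniformly to a positive circle $\xi^\infty$.

We claim that along a subsequence there are a dense set $\Delta\subset\RP$ and a positive map $\eta:\Delta\to\cF$ with the following property:
\begin{equation}\label{eq:dense}
\text{each }\theta\in\Delta\text{ is the limit of points }\theta_j\text{ with }\xi_j(\theta_j)\to\eta(\theta).
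\end{equation}

Suppose first that $d(o,\partial P_j)\to\infty$. Then the arcs $[a_i,b_i]$ and the gaps between them become uniformly small. The attracting point of $r_ir_{i+1}$ lies in $[a_i,b_i]$. By Lemma \ref{lem:prox}, its image under $\xi_j$ lies in $\cD(\xi^j(a_i),\xi^j(b_i))$, and the diameters of these diamonds tend to $0$ by (P1). So \eqref{eq:dense} holds with $\Delta=\RP$ and $\eta=\xi^\infty$.

Otherwise, a subsequence of $P_j$ converges to a regular right-angled polygon with infinitely many sides, inscribed in a horocycle. Its reflection group $\Gamma_\infty$ is normal in the lattice obtained by adding the parabolic symmetry of the polygon. So the set $\Delta$ of attracting points of hyperbolic elements of $\Gamma_\infty$ is dense.

Any finitely many of these elements are words in the reflections in finitely many consecutive sides. These sides are part of a compact polygon of the type considered above, to which we apply the construction with the flags given by $\xi^\infty$. In the resulting representation, our words are proximal and their attracting flags form a positive tuple. The images of the words do not depend on the compact polygon, and they are the limits of the images of the same words under $\rho_j$. Attracting flags of proximal elements vary continuously, so \eqref{eq:dense} holds in this case too.

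Now enclose $\infty,-1,0,1$ in the interiors of four disjoint closed arcs with endpoints in $\Delta$. Since $\xi_j$ is positive, \eqref{eq:dense} shows that every limit of $\xi_j(\infty,-1,0,1)$ has one flag in each of the four corresponding closed diamonds of $\eta$. Such a quadruple is positive by (P3). This is a contradiction.

\smallskip
\emph{Convergence.}
For the fixed circle $\xi$ and the polygons centered at $o$, we are in the first case, with $\eta=\xi$. Enclosing each point in small arcs as above shows that $\xi_j\to\xi$ pointwise. The convergence is uniform by Lemma \ref{lem:compact}.
\end{proof}

\subsection{Approximation of harmonic maps}
Here $X$ is again the Siegel space. We solve the Hitchin equation on smaller discs, each with its own complete metric. Exhaustions by Dirichlet problems are used in a similar way in \cite{LM}.

\begin{proposition}\label{prop:deform}
For every $f\in\cH(\Lambda)$ there are $\Lambda'$ and maps $f_r\in\cH(\Lambda')$, $0\leq r<1$, with the following properties.
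\begin{enumerate}[(a)]
\item $f_0$ is the diagonal disc, and $(f_r)_{r\leq r_0}$ is a uniform path for every $r_0<1$.
\item Some limit of $f_r$ as $r\to1$, modulo $\Sp$, is joined to $f$ by a uniform path in $\cH(\Lambda')$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $(V,\beta,\gamma,h)$ be the data of $f$, and write $h=pH$. Let $B(H)$ and $B'(H)$ denote $\beta^*\beta$ and $\gamma\gamma^*$, computed with the metric $H$. For $0<r\leq1$, put $p_r=(r^2-|z|^2)/r$ on the disc $\DD_r$ of radius $r$. Then $p_1=p$ and $\ddb\log p_r=-p_r^{-2}$. So for any metric $H'$,
\begin{equation}\label{eq:E}
\mathcal E(p_rH')=\Omega(H')+p_r^{-2}\big(B(H')-1\big)-p_r^2B'(H').
\end{equation}
The eigenvalues of $B=B(H)$ are the $\sigma_i^2$, and $B'(H)=O(p^{-4})$. Equation \eqref{eq:hitchin} then gives $\Omega(H)=O(p^{-2})$. By compactness of $\cH(\Lambda)$, the covariant derivatives of $B$ are bounded in the hyperbolic metric of $\DD$. The metric $H^\natural=HB^{1/2}$ is therefore comparable to $H$, and satisfies $B(H^\natural)=1$ and $\Omega(H^\natural)=O(p^{-2})$.

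\smallskip
\emph{An approximate solution on $\DD_r$.}
For $r<1$, put $\tau=p_r/p$, so that $0<\tau\leq r$. A direct computation gives
\begin{equation}\label{eq:tau}
\ddb\log\tau=-\frac{1-\tau^2}{p_r^2},\qquad|\partial_z\log\tau|=\frac{|z|}{r}\,\frac{1-r\tau}{p_r}\leq\frac{1-\tau^2}{p_r}.
\end{equation}
Let $\chi$ be a smooth function with values in $[0,1]$, equal to $1$ on $(-\infty,1/3]$ and to $0$ on $[2/3,\infty)$. Set
$$h_r^0=p_r\,HB^{\chi(\tau)/2}.$$
We estimate $\mathcal E(h_r^0)$ in three regions.
\begin{itemize}
\item Where $\tau\geq2/3$, we subtract the equation $\mathcal E(pH)=0$ from \eqref{eq:E}. The error is $O((1-\tau^2)p_r^{-2})$.
\item Where $\tau\leq1/3$, the middle term of \eqref{eq:E} vanishes. The error is $O(p^{-2})=O(\tau^2p_r^{-2})$.
\item In between, the error is $O(p_r^{-2})$, by \eqref{eq:tau}.
\end{itemize}
Using \eqref{eq:tau} again, we conclude that, with constants independent of $r$,
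$$|\mathcal E(h_r^0)|\leq C\,\tau^{1/2}(1-\tau^2)\,p_r^{-2}\leq-4C\,\ddb\,\tau^{1/2}.$$

\smallskip
\emph{The maps $f_r$.}
Solve the Dirichlet problem with boundary values $h_r^0$ on closed discs exhausting $\DD_r$. By \eqref{eq:simpson} and the maximum principle, these solutions have a limit $h_r$ on $\DD_r$ that solves \eqref{eq:hitchin} and satisfies
\begin{equation}\label{eq:close}
\delta(h_r^0,h_r)\leq C\tau^{1/2}.
\end{equation}
By \eqref{eq:simpson}, it is the only solution with $\delta(h_r^0,h_r)\to0$ on $\partial\DD_r$.

Let $f_r$ be the associated harmonic map, carried to $\DD$ by $z\mapsto rz$. In a holomorphic frame, its data are $\beta(rz)$, $r^2\gamma(rz)$ and $r^{-1}h_r(rz)$. The metric $h_r$ is uniformly comparable to $p_rH$, and $p_r\leq p$. So $f_r\in\cH(\Lambda')$, with $\Lambda'$ independent of $r$.

For $r=0$ we take the data $\beta(0)$, $0$ and $pH^\natural(0)$, which describe the diagonal disc. The rescaled Higgs fields and approximate solutions are continuous in $r\in[0,1)$. By \eqref{eq:close} and uniqueness, so are the rescaled solutions, on compact subsets of $\DD$.

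Finally, let $r_j\leq r_0<1$ and $z_j\to\partial\DD$. On hyperbolic balls of fixed radius around $z_j$, the functions $\beta(r_jz)$ and $H^\natural(r_jz)$ become constant, the hyperbolic norm of $\gamma(r_jz)$ tends to $0$, and so does $\tau(r_jz)$. By \eqref{eq:close}, the maps $f_{r_j}$ recentered at $z_j$ converge to the diagonal disc modulo $\Sp$. This proves (a).

\smallskip
\emph{The last path.}
As $r\to1$, the metrics $h_r^0$ converge to $h$ on compact sets. By \eqref{eq:close}, a subsequence of $h_r$ converges to a solution $h'$ on $\DD$ with $\delta(h,h')\leq C$. For $t\in[0,1]$, solve the Dirichlet problem on closed discs exhausting $\DD$, with boundary values $h'(h'^{-1}h)^t$. For $t=0$ and $t=1$ the solutions are $h'$ and $h$. By \eqref{eq:simpson}, the solutions for $t$ and $s$ satisfy $\delta\leq C|t-s|$.

A diagonal limit gives solutions $\hat h_t$ on $\DD$, going from $h'$ to $h$, with $\delta(\hat h_t,\hat h_s)\leq C|t-s|$. They are uniformly comparable to $h$, so their harmonic maps lie in $\cH(\Lambda')$ after increasing $\Lambda'$. By compactness of $\cH(\Lambda)$, the interior estimates for these solutions are uniform on all hyperbolic balls of a given radius. Hence the maps form a uniform path, which proves (b).
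\end{proof}

\section{The proof of the main theorems}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $\xi$ be a $\cK$-quasi-symmetric positive circle. Proposition \ref{prop:approx} gives equivariant $\cK'$-quasi-symmetric positive circles $\xi_j$ converging uniformly to $\xi$. By Proposition \ref{prop:closed}, there are equivariant harmonic maps $f_j$ whose Lipschitz constants and distances to $c_{\xi_j}$ are bounded in terms of $\cK$.

Since $c_{\xi_j}\to c_\xi$ pointwise, a subsequence of $f_j$ converges to a harmonic map $f$. Its Lipschitz constant and its distance to $c_\xi$ are bounded in terms of $\cK$. By Lemma \ref{lem:coarse}, $f$ is a $\Theta$-quasi-isometric embedding with boundary map $\xi$.

By the same lemma, any $\Theta$-quasi-isometric embedding with a positive boundary map $\xi$ is at bounded distance from $c_\xi$, and $\xi$ is quasi-symmetric. Both uniqueness statements now follow from Lemma \ref{lem:unique}.
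\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
$(1)\Rightarrow(3)$. By the proof above, $f$ is Lipschitz and is a smooth limit of the equivariant maps $f_j$. For large $j$, the circles $\xi_j$ are increasing. After passing to subgroups of finite index, their representations lift to $\Sp$, and they are maximal by \cite{BIW}. For a maximal representation, the block $\beta$ of the Higgs field is an isomorphism \cite{GGM}. By Lemma \ref{lem:schwarz}, $\sigma_n\geq1$ for $f_j$, and hence for $f$.

$(3)\Rightarrow(2)$ is clear.

$(2)\Rightarrow(1)$. We have $f\in\cH(\Lambda)$ for some $\Lambda$, so Proposition \ref{prop:deform} applies. The diagonal disc is monotone. By Lemma \ref{lem:path}, each $f_r$ is monotone. Their limit is monotone by Proposition \ref{prop:proper}, and then so is $f$, by Lemma \ref{lem:path} again. By Theorem \ref{thm:A}, the boundary map of $f$ is quasi-symmetric and $f$ is its harmonic extension.

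It remains to compare the constants. The proof of Theorem \ref{thm:A} bounds the Lipschitz constant of $f$ in terms of $\cK$. Conversely, if $f$ is $\Lambda$-Lipschitz with $\Lambda\geq1$, then $f\in\cH(\Lambda)$ by (3). Proposition \ref{prop:proper} then gives a set $\cK$ that depends only on $\Lambda$ and $n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By uniqueness, a harmonic extension is equivariant if and only if its boundary map is. So the bijection of Theorem \ref{thm:B} restricts to the equivariant objects. For a maximal representation of a closed surface group, the equivariant harmonic map satisfies condition (2), by \cite{GGM} and compactness of the surface. The bounds of Theorem \ref{thm:B} therefore apply to it.
\end{proof}

\end{document}
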